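# Gradient estimates for weakly harmonic maps and focal points of the target

Claude

*Autonomous unpublished manuscript*

## Abstract

Let $N$ be a closed surface of negative Euler characteristic with an arbitrary smooth metric, or a closed manifold with Anosov geodesic flow. We show that, on domains of dimension at least three, interior and boundary gradient estimates hold for all weakly harmonic maps into $N$ if and only if $N$ has no focal points. If $N$ has focal points, every smooth map into $N$ is a weak $H^1$-limit of everywhere discontinuous weakly harmonic maps with the same boundary values. Thus the absence of harmonic spheres does not make weakly harmonic maps regular, and weakly harmonic maps are not closed under weak convergence.

## Introduction

Throughout, $M$ is a compact Riemannian manifold of dimension $n\ge3$, possibly with boundary, and $N$ is a closed Riemannian manifold of dimension at least two. Both are smooth and connected. Our subject is the estimate

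$$\|\nabla u\|_{L^\infty(M)}\le C(M,N,\phi,E),\qquad\text{where } u|_{\partial M}=\phi,\quad \int_M|\nabla u|^2\le E. \tag{0.1}$$

Suppose that $N$ carries no harmonic $\mathbb S^l$ for $2\le l\le n-1$. Lin [Li, Theorems A and B] proved the interior form of (0.1) for *stationary* harmonic maps, and the full estimate for *smooth* ones. This leaves the following question:

For which targets does (0.1) hold for every weakly harmonic map?

A conjecture usually attributed to Lin (cf. [LW]) asserts that the absence of harmonic spheres already makes all weakly harmonic maps smooth. We disprove it, and we find the correct condition for two classes of targets.

Recall that $N$ has *no focal points* if every nontrivial Jacobi field with $J(0)=0$ satisfies $\langle J,J'\rangle>0$ for $t>0$.

**THEOREM A.** *Let $N$ be a surface with $\chi(N)<0$, or let its geodesic flow be Anosov. For each $M$ the following are equivalent.*

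(i) *$N$ has no focal points.*

(ii) *Every weakly harmonic map $M\to N$ with smooth boundary values is smooth and satisfies* (0.1).

(iii) *Every weakly harmonic map $M\to N$ has a point of continuity.*

(iv) *The weak $H^1$-limit of a sequence of weakly harmonic maps $M\to N$ is weakly harmonic.*

*Condition* (i) *implies the other three for every closed $N$.*

No stationarity or monotonicity is assumed, in the interior or at the boundary. The sufficiency of (i) is proved by the classical convexity method of [HKW] and [GH]. The main point is its necessity, which holds in a strong form. We write $\tau(u)$ for the tension field.

**THEOREM B.** *Suppose that $N$ has focal points. Suppose also that either its geodesic flow is Anosov, or $N$ is a surface whose geodesic flow has positive topological entropy. Then for every smooth $u_0:M\to N$ and every $\varepsilon>0$ there is a weakly harmonic map $u$ with $u=u_0$ on $\partial M$,*

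$$\int_M|u-u_0|\le\varepsilon,\qquad \int_M|\nabla(u-u_0)|^2\le C(n,N)\Big(\int_M|\tau(u_0)|+\varepsilon\Big),$$

*whose essential range on every nonempty open subset of $M$ is all of $N$.*

The entropy is positive for every metric on a surface with $\chi<0$ [D]. Anosov metrics with focal points were constructed by Gulliver [G].

**COROLLARY.** *Every closed hyperbolic surface has real analytic metrics, arbitrarily $C^1$-close to the given one, which carry no harmonic $\mathbb S^l$ for any $l\ge2$ and for which the conclusion of Theorem B holds for every $n\ge3$. Their universal covers support strictly convex functions.*

The closest earlier result is Rivière's construction [R] of everywhere discontinuous weakly harmonic maps from $B^3$ to $\mathbb S^2$. It proceeds by inserting dipoles, and so relies on the harmonic spheres in the target. The question in (iv) is recorded as open for general targets in [W].

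The stationary theory has advanced a great deal since [Li]. Naber and Valtorta proved the rectifiability of the singular strata [NV1] and the energy identity [NV2]. A $W^{2,1}$ estimate is proved in [DWW], and singular sets of dimension $n-2$ are constructed in [JLY] for a target containing harmonic spheres. These works do not address maps which fail to be stationary.

To prove Theorem B we attach a *cost* $\Phi(\xi)$ to each $\xi\in T_pN$. It is the infimum of $\int|\tau(U)|$ over smooth maps $U:\mathbb R^n\to N$ which look at infinity like the potential of a point charge $\xi$.

**THEOREM C.** *For every closed $N$, the function $\Phi$ is convex on each tangent space, and on the unit tangent bundle it is a Lipschitz first integral of the geodesic flow. If $\Phi\equiv0$, the conclusion of Theorem B holds.*

We then show that, if $\Phi$ does not vanish, unstable horospheres must be convex. Under our hypotheses this excludes focal points. The successive removal of errors is in the spirit of [R] and of convex integration. The scale at which we insert the maps $U$ is the critical scale for perforated domains [CM].

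The convex functions in the Corollary grow exponentially. With quadratic growth, a condition considered by Ding and Lin [DL], interior regularity returns. Let $\widetilde N$ be the universal cover of $N$, with base point $o$.

**THEOREM D.** *Suppose $\widetilde N$ supports a smooth proper function $f\ge0$ with $\nabla^2f>0$ and $|\nabla f|\le C(1+d(\cdot,o))$. Then every weakly harmonic map from an open subset of $\mathbb R^n$ into $N$ is smooth.*

Section 1 introduces $\Phi$. Theorem C is proved in Sections 2 and 3, and Theorem B and the Corollary in Section 4. Section 5 contains the proofs of Theorems A and D, and an example showing that the entropy hypothesis cannot be omitted.

## 1. Preliminaries

Embed $N$ isometrically in $\mathbb R^K$, and let $\Pi$ be the nearest point projection of a tubular neighborhood onto $N$. For a smooth map into $N$,

$$\tau(u)=\Delta u+A(u)(\nabla u,\nabla u)$$

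is the tangential part of $\Delta u$. A map $u\in H^1(M,N)$ is *weakly harmonic* if $\tau(u)=0$ in the sense of distributions in the interior of $M$.

For a map $W$ into the tubular neighborhood, $\tau(\Pi W)=D\Pi(W)\Delta W+B(W)(\nabla W,\nabla W)$, where $B$ is smooth. Hence, if $v$ takes values in $N$ and $|w|$ is small,

$$\big|\tau(\Pi(v+w))-\tau(v)-D\Pi(v+w)\Delta w\big|\le C\big(|w|(|\Delta v|+|\nabla v|^2)+|\nabla v||\nabla w|+|\nabla w|^2\big). \tag{1.1}$$

Let $G(x)=|x|^{2-n}/((n-2)|\mathbb S^{n-1}|)$, so that $-\Delta G=\delta_0$.

*Definition* 1.1. A *block with charge* $\xi\in T_pN$ is a smooth map $U:\mathbb R^n\to N$ such that

$$\nabla^k(U-p-G\xi)=O(|x|^{1-n-k})\quad\text{as }|x|\to\infty,\qquad k=0,1,2. \tag{1.2}$$

Its *cost* is $\int|\tau(U)|$ and its *energy* is $\int|\nabla U|^2$. We let $\Phi(\xi)$ be the infimum of the costs of blocks with charge $\xi$.

For a block, $|\Delta U|$ and $|\nabla U|^2$ are integrable. Replacing $U$ by $U(x/\ell)$ multiplies the charge, cost and energy by $\ell^{n-2}$. Translations preserve (1.2). Since $2(n-2)\ge n-1$, terms quadratic in $U-p$ are absorbed in the remainder in (1.2). In particular, if $F:N\to N$ is smooth, then $F\circ U$ is a block with charge $dF(\xi)$.

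**LEMMA 1.2.** (i) *$\Phi(\lambda\xi)=\lambda\Phi(\xi)$ for $\lambda\ge0$, and $0\le\Phi(\xi)\le|\xi|$.*

(ii) *On each $T_pN$, $\Phi$ is subadditive, hence convex and $1$-Lipschitz.*

(iii) *$\Phi$ is upper semicontinuous on $TN$.*

(iv) *If $\Phi\equiv0$, there is $C_0$ such that every $\xi$ is the charge of a block of cost at most $|\xi|/2$ and energy at most $C_0|\xi|$.*

*Proof.* Homogeneity follows by scaling. Let $\rho\in C_c^\infty(\mathbb R^n)$ be radial and nonnegative, with integral one. The block $U=\exp_p((G*\rho)\xi)$ has $|\tau(U)|=\rho|\xi|$. This proves (i).

Let $U_1,U_2$ have charges $\xi_1,\xi_2\in T_pN$. For large $|a|$,

$$U(x)=\Pi\big(U_1(x-a)+U_2(x+a)-p\big)$$

is a block with charge $\xi_1+\xi_2$. On the half-space $x\cdot a\ge0$ put $w=U_2(x+a)-p$. There $\sup|w|$ and $\int(|\Delta w|+|\nabla w|^2)$ tend to zero as $|a|\to\infty$. By (1.1), the cost of $U$ on this half-space is at most $\int|\tau(U_1)|+o(1)$. The other half-space is treated in the same way, and (ii) follows.

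Let $U$ have charge $\xi\ne0$. As $\xi'\to\xi$ in $TN$, we can choose diffeomorphisms $F$ of $N$ which tend to the identity in $C^2$ and satisfy $dF(\xi)=\xi'$. Since

$$\tau(F\circ U)=dF(\tau(U))+\nabla dF(\nabla U,\nabla U),$$

the cost and energy of $F\circ U$ tend to those of $U$. Together with (i) this gives (iii). It also gives (iv), by compactness of the unit tangent bundle and scaling. □

## 2. Cancellation of the tension field

The next lemma replaces the tension of a map in a small ball by the tension of a block.

**LEMMA 2.1.** *Let $u$ be smooth near an interior point $x_0$ of a Riemannian $n$-manifold, let $U$ be a block with charge $\xi=-\tau(u)(x_0)$, and let $\varepsilon>0$. For every sufficiently small $s$ there is a smooth map $u_s$, equal to $u$ outside a compact subset of $B_s=B_s(x_0)$, such that*

$$\int_{B_s}|\tau(u_s)|\le|B_s|\Big(\int|\tau(U)|+\varepsilon\Big),$$

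$$\int_{B_s}|\nabla(u_s-u)|^2\le|B_s|\Big(C(N)\int|\nabla U|^2+\varepsilon\Big),\qquad \int_{B_s}|u_s-u|\le\varepsilon|B_s|.$$

*Proof.* Use normal coordinates at $x_0$, with Euclidean Laplacian $\Delta_0$, and put $p=u(x_0)$. The constants $C$ below may depend on $u,U,\varepsilon$, but not on $s$. Let $m$ be the Euclidean volume of $B_s$, and set

$$\ell=m^{1/(n-2)},\qquad r=\sqrt{\ell s}.$$

As $s\to0$ we have $|B_s|/m\to1$ and $\ell/r=r/s\to0$. Write

$$V(x)=U(x/\ell)=p+mG\xi+R,\qquad |\nabla^kR|\le Cm\ell|x|^{1-n-k}\quad(|x|\ge\ell,\ k\le2).$$

Choose a radial function $\rho\in C_c^\infty(B_1)$ whose mean value on the Euclidean unit ball is one, and such that the mean value of $|\xi||\rho-1|$ is less than $\varepsilon/2$. Put $\psi=G*\rho(\cdot/s)$. Then $|\nabla^k\psi|\le Cs^{2-k}$, and $\psi=mG$ near $\partial B_s$ by Newton's theorem. Take $\zeta\in C_c^\infty(B_{1/2})$ with $\zeta=1$ on $B_{1/4}$, and define

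$$w=V-p-\psi\xi-(1-\zeta(x/s))R=(mG-\psi)\xi+\zeta(x/s)R.$$

The first expression shows that $w$ is smooth, and the second that it has compact support in $B_s$. We set $u_s=\Pi(u+w)$; the estimates below show that this is well defined. On $B_s$,

$$|\nabla^k(V-p)|+|\nabla^kw|\le Cm|x|^{2-n-k},\qquad k=0,1,2. \tag{2.1}$$

We have $|(\Delta-\Delta_0)f|\le C(|x||\nabla^2f|+|\nabla f|)$ for any $f$, and $\int|\nabla V|^2\le Cm$. So passing to the Euclidean metric changes $\Delta V$, $\Delta w$ and $\tau(V)$ by $O(ms)$ in $L^1(B_s)$.

On $B_r$ we have $u+w=V+e$, where $e=u-p-\psi\xi$ satisfies $|e|\le Cs$ and $|\nabla e|+|\Delta e|\le C$. Applying (1.1) to $V$ and $e$, we get

$$\int_{B_r}|\tau(u_s)|\le m\int|\tau(U)|+C(r^n+ms)=m\int|\tau(U)|+o(m).$$

On $B_s\setminus B_r$ we apply (1.1) to $u$ and $w$. By (2.1), on this annulus

$$\sup|w|\le C(\ell/r)^{n-2},\qquad\int|\nabla w|\le Cms,\qquad\int|\nabla w|^2\le Cm(\ell/r)^{n-2}.$$

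Moreover $\Delta_0w=\rho(x/s)\xi+\Delta_0(\zeta(x/s)R)$, and the last term has $L^1$ norm at most $Cm\ell/r$ there. Finally, $\tau(u)=-\xi+o(1)$ and $D\Pi(u+w)\xi=\xi+o(1)$ uniformly. Therefore

$$\int_{B_s\setminus B_r}|\tau(u_s)|\le|\xi|\int_{B_s}|\rho(x/s)-1|\,dx+o(m)\le\tfrac12\varepsilon m+o(m).$$

This proves the first estimate.

For the other two, note that $|u_s-u|\le C|w|$ and $|\nabla(u_s-u)|\le C(N)(|\nabla w|+|w||\nabla u|)$. On $B_s$ the function $w$ is bounded, $\int|w|\le Cms^2$, and $\nabla w=\nabla V+O(s)$. Since $V$ has energy $m\int|\nabla U|^2$, both estimates follow. □

**LEMMA 2.2.** (i) *Every block $U$ with charge $\xi$ satisfies*

$$\Phi(\xi)\le\int_{\mathbb R^n}\Phi(-\tau(U)). \tag{2.2}$$

(ii) *Suppose $\Phi\equiv0$. For every smooth $u:M\to N$ and $\varepsilon>0$ there is a smooth $v$, equal to $u$ near $\partial M$, with*

$$\int|\tau(v)|<\tfrac12\int|\tau(u)|+\varepsilon,\qquad\int|\nabla(v-u)|^2<C_1\int|\tau(u)|+\varepsilon,\qquad\int|v-u|<\varepsilon, \tag{2.3}$$

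*where $C_1=C_1(n,N)$. The value of $v$ at one given interior point can be prescribed.*

*Proof.* Given $\varepsilon>0$, choose a ball $\Omega$ outside which $\int|\tau(U)|<\varepsilon$. At each Lebesgue point of $\Phi(-\tau(U))$ in $\Omega$, apply Lemma 2.1 with a block of nearly least cost. For every small ball $B$ centered there, we obtain a modification of $U$ in $B$ whose cost in $B$ is at most

$$\int_B\Phi(-\tau(U))+\varepsilon|B|/|\Omega|.$$

By Vitali's theorem there are finitely many disjoint such balls in $\Omega$, outside whose union $\int|\tau(U)|<2\varepsilon$. Modifying $U$ in all of them gives a block with charge $\xi$ and cost at most $\int\Phi(-\tau(U))+3\varepsilon$. This proves (i).

The same covering argument in the interior of $M$, with the blocks of Lemma 1.2(iv), gives (2.3). To prescribe the value $z$ at a point $x_1$, put $p=v(x_1)$. Choose a smooth $V:\mathbb R^n\to N$ with $V(0)=z$ and $V=p$ outside $B_{1/2}$. In $B_\ell(x_1)$ replace $v$ by $\Pi(V(x/\ell)+v-p)$. The $k$th derivatives of this map are $O(\ell^{-k})$, so its cost and energy in $B_\ell$ are $O(\ell^{n-2})$. Thus (2.3) persists for small $\ell$. □

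**PROPOSITION 2.3.** *If $\Phi\equiv0$, the conclusion of Theorem B holds.*

*Proof.* Enumerate the triples $(D_k,z_k,r_k)$, where $D_k$ belongs to a countable base of balls in the interior of $M$, $z_k$ belongs to a countable dense subset of $N$, and $r_k>0$ is rational. Put $F_k(y)=(r_k-|y-z_k|)_+$.

Obtain $u_k$ from $u_{k-1}$ by Lemma 2.2(ii), with error $\varepsilon_k$ and with the value $z_k$ at a point of $D_k$. Then $a_k=\int_{D_k}F_k(u_k)>0$. We choose

$$\varepsilon_k=4^{-k}\min\{\varepsilon,a_1,\dots,a_{k-1}\}.$$

With $L=\int|\tau(u_0)|+\varepsilon$, the inequalities (2.3) give

$$\int|\tau(u_k)|\le2^{-k}L,\qquad\int|\nabla(u_k-u_{k-1})|^2\le C2^{-k}L.$$

So $u_k$ converges strongly in $H^1$ to a map $u$ with the required boundary values and estimates. Strong convergence implies $A(u_k)(\nabla u_k,\nabla u_k)\to A(u)(\nabla u,\nabla u)$ in $L^1$. Since $\tau(u_k)\to0$ in $L^1$, the map $u$ is weakly harmonic.

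Finally, $F_k$ is $1$-Lipschitz and $\int|u-u_k|<a_k$. Hence $\int_{D_k}F_k(u)>0$ for every $k$, which is the assertion about the essential range. □

## 3. The cost function and the geodesic flow

Let $\pi:SN\to N$ be the unit tangent bundle, let $g^t$ be the geodesic flow, and put $\gamma_v(t)=\pi(g^tv)$. We first allow blocks to have a crease along a sphere.

**LEMMA 3.1.** *Let $U:\mathbb R^n\to N$ be continuous, smooth on each of $\{|x|\le r\}$ and $\{|x|\ge r\}$, and satisfy* (1.2). *On $\partial B_r$ let $\eta$ be the radial derivative from inside minus the radial derivative from outside. Then*

$$\Phi(\xi)\le\int_{\partial B_r}\Phi(\eta)+\int_{|x|\ne r}|\tau(U)|.$$

*Proof.* Let $\sigma$ be the surface measure on $\partial B_r$. The singular part of $\Delta U$ is $-\eta\sigma$. Let $\rho_\delta$ be a standard mollifier, let $\zeta\in C_c^\infty$ equal one near $\partial B_r$, and consider the blocks

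$$U_\delta=\Pi\big(U+\zeta(U*\rho_\delta-U)\big).$$

They agree with $U$ outside a fixed compact set and converge to it uniformly. Their gradients are bounded and converge almost everywhere. By the formula preceding (1.1),

$$-\tau(U_\delta)=(\sigma*\rho_\delta)\,\eta_\delta+e_\delta .$$

Here $\eta_\delta$ and $e_\delta$ are tangent along $U_\delta$, the difference $\eta_\delta(x)-\eta(rx/|x|)$ tends to zero uniformly where $\sigma*\rho_\delta>0$, and $\int|e_\delta|\to\int_{|x|\ne r}|\tau(U)|$. By (2.2) and Lemma 1.2,

$$\Phi(\xi)\le\int(\sigma*\rho_\delta)\,\Phi(\eta_\delta)+\int|e_\delta|.$$

Let $\delta\to0$ and use upper semicontinuity. □

*Proof of Theorem* C. It remains to prove the invariance and the Lipschitz bound. Lemma 3.1, applied to $U=\gamma_v(\min\{G,t\})$, gives

$$\Phi(v)\le\Phi(g^tv)\qquad(t>0). \tag{3.1}$$

By upper semicontinuity, $\Phi$ is therefore constant on every forward recurrent orbit. Such orbits are dense, by Poincaré's recurrence theorem.

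Fix $t_0>0$ smaller than the injectivity radius, and let $v'$ be close to $v$. The short geodesic from $\pi(v)$ to $\pi(g^{t_0}v')$ has initial and final unit tangents within $Cd(v,v')$ of $v$ and $g^{t_0}v'$, respectively. By (3.1) and Lemma 1.2(ii),

$$\Phi(v)\le\Phi(g^{t_0}v')+Cd(v,v'). \tag{3.2}$$

Let $v'\to v$ through recurrent vectors. For these we may replace $\Phi(g^{t_0}v')$ by $\Phi(g^{-t}v')$. Upper semicontinuity then gives $\Phi(v)\le\Phi(g^{-t}v)$. Together with (3.1) this proves invariance, and (3.2) becomes the Lipschitz bound. □

Call $v\in S_pN$ *critical* if $\Phi|_{T_pN}$ is differentiable at $v$ with gradient $\Phi(v)v$. The following lemma connects $\Phi$ with focal points.

**LEMMA 3.2.** *Let $q\in SN$ lie on a hyperbolic closed orbit, and suppose $\alpha=\Phi(q)>0$. Let $v(s)$ be a smooth curve in the strong unstable manifold $W^{uu}(q)$, with $v(s)$ critical for small $|s|$. Put $c(s,t)=\gamma_{v(s)}(t)$ and $J(t)=\partial_sc(0,t)$. Then $\langle J,J'\rangle(0)\ge0$.*

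*Proof.* By invariance and continuity, $\Phi(g^tv(s))=\alpha$ for all $s,t$. If $P$ is the period of $q$, then $g^{-P}$ is a smooth contraction near $q$ in $W^{uu}(q)$, in a suitable metric. The first two derivatives of its iterates decay exponentially. Thus, for some $\lambda>0$ and all small $|s|$,

$$|\partial_sc|+|\nabla_s\partial_tc|+|\nabla_s\partial_sc|\le Ce^{\lambda t}\qquad(t\le0). \tag{3.3}$$

Fix a small $\delta>0$. In normal coordinates at $c(0,0)$, let $H:\overline B_1\to N$ be the componentwise harmonic extension of $\omega\mapsto c(\delta\omega_1,0)$, $\omega\in\mathbb S^{n-1}$. Let $\zeta$ be smooth, with $\zeta=0$ on $(-\infty,1]$ and $\zeta=1$ on $[2,\infty)$. For $T>2$ define $r$ by $G=T$ on $\partial B_r$, and set

$$U(x)=\begin{cases}H(x/r),&|x|\le r,\\ c\big(S(x),\,G(x)-T\big),&|x|\ge r,\end{cases}\qquad S(x)=\delta\,\zeta(G(x))\frac{x_1}{|x|}.$$

This map satisfies the hypotheses of Lemma 3.1, with charge $g^{-T}v(0)$.

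For $|x|>r$, since $\Delta G=0$ and $\nabla_t\partial_tc=0$,

$$\tau(U)=\Delta S\,\partial_sc+|\nabla S|^2\,\nabla_s\partial_sc+2(\nabla S\cdot\nabla G)\,\nabla_s\partial_tc.$$

This vanishes where $G\le1$. Elsewhere it is bounded by $C|x|^{-2}e^{\lambda(G-T)}$, by (3.3). Now $|x|^{-1}=|\nabla G|/((n-2)G)$ and $\int_{\{G=t\}}|\nabla G|=1$. The coarea formula gives

$$\int_{|x|>r}|\tau(U)|\le C\int_1^Tt^{-2}e^{\lambda(t-T)}dt=O(T^{-2}).$$

Put $\kappa=|\mathbb S^{n-1}|r^{n-2}=1/((n-2)T)$. The jump at $r\omega$ is

$$\eta=|\partial B_r|^{-1}\big(v(\delta\omega_1)+\kappa\,\partial_\nu H(\omega)\big),$$

and the cost inside $B_r$ is $r^{n-2}\int_{B_1}|\tau(H)|$. Lemma 3.1 therefore yields

$$0\le\int_{\mathbb S^{n-1}}\Big(\Phi\big(v(\delta\omega_1)+\kappa\,\partial_\nu H\big)-\alpha\Big)+\kappa\int_{B_1}|\tau(H)|+O(\kappa^2).$$

Divide by $\kappa$ and let $T\to\infty$, keeping $\delta$ fixed. By criticality and dominated convergence,

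$$0\le\alpha\int_{\mathbb S^{n-1}}\langle v(\delta\omega_1),\partial_\nu H\rangle+\int_{B_1}|\tau(H)|. \tag{3.4}$$

We expand (3.4) in $\delta$. In the normal coordinates, $H=\delta x_1J(0)+O(\delta^2)$ in $C^1(\overline B_1)$, and $v(s)=v(0)+sJ'(0)+O(s^2)$. On the image of $H$ the metric is Euclidean up to $O(\delta^2)$, and the Christoffel symbols are $O(\delta)$. Hence $\tau(H)=O(\delta^3)$ and

$$\langle v(\delta\omega_1),\partial_\nu H\rangle=v(0)\cdot\partial_\nu H+\delta^2\omega_1^2\langle J,J'\rangle(0)+O(\delta^3).$$

The first term on the right has integral zero, because the components of $H$ are harmonic. Divide (3.4) by $\delta^2$ and let $\delta\to0$. □

## 4. Targets with focal points

By Theorem C, it suffices for Theorem B to show that $\Phi\equiv0$. We refer to [KH] for the standard facts of hyperbolic dynamics, and begin with a familiar comparison argument.

**LEMMA 4.1.** *Suppose that along every unit speed geodesic $\gamma:[0,\infty)\to N$ there is a symmetric solution $Q\ge0$ of $Q'+Q^2+R(\cdot,\gamma')\gamma'=0$ on $(\gamma')^\perp$. Then $N$ has no focal points.*

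*Proof.* It suffices to consider a nontrivial normal Jacobi field with $J(0)=0$. Differentiation gives $\langle J'-QJ,J\rangle'=|J'-QJ|^2$, which is positive at $t=0$. Thus $\langle J',J\rangle>\langle QJ,J\rangle\ge0$ for $t>0$. □

*Proof of Theorem* B *in the Anosov case.* The flow preserves volume, so it is transitive and its closed orbits are dense. By Theorem C, $\Phi(\xi)=\alpha|\xi|$ for a constant $\alpha$. In particular, every unit vector is critical.

Suppose $\alpha>0$. By Lemma 3.2, $\langle J,J'\rangle\ge0$ for unstable Jacobi fields along closed geodesics. The unstable bundle is continuous, so the same holds along every geodesic. A nontrivial unstable field then has no zero, since it would otherwise vanish on a half-line.

Hence the unstable fields define an endomorphism $Q$ of $(\gamma')^\perp$ by $QJ=J'$. It solves the Riccati equation and is nonnegative. It is symmetric, because the Wronskian of two unstable fields is constant and tends to zero at $-\infty$. By Lemma 4.1, $N$ has no focal points, contrary to assumption. So $\alpha=0$. □

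*Proof of Theorem* B *for surfaces.* We use Katok's theorem ([K1], [K2]; see also [LS]): a smooth flow without fixed points on a closed three-manifold, with positive topological entropy, has a hyperbolic closed orbit with a transverse homoclinic orbit.

The geodesic flow thus has a *horseshoe* $\Lambda$. This is a compact transitive hyperbolic set with dense closed orbits, whose cross-section is locally the product of a stable and an unstable Cantor set. By Theorem C, $\Phi$ equals a constant $\alpha$ on $\Lambda$, and on every orbit asymptotic to $\Lambda$ in either time direction.

*Step* 1. *Choice of a closed orbit.* In a cross-section, take three points of $\Lambda$ on one local stable curve, and a periodic point $q\in\Lambda$ close to the middle one. The local unstable curves of the two outer points cross the stable curve of $q$ transversally, on opposite sides of $q$.

Apply the even iterates of the return map of $q$ to these two curves. By the inclination lemma, the images contain arcs which converge in $C^1$ to the local unstable curve of $q$, from its two sides. Let $W^u(q)$ be the weak unstable manifold. Transporting the arcs by the flow, we obtain:

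(∗) Every point of $W^u(q)$ lies in a piece $\Sigma$ of $W^u(q)$ which is the $C^1$-limit, from each side, of surfaces $\Sigma_k^\pm$. These are disjoint from $\Sigma$ and consist of vectors backward asymptotic to $\Lambda$.

Let $v:\mathbb R\to W^{uu}(q)$ be a regular parametrization with $v(0)=q$. Put $c(s,t)=\gamma_{v(s)}(t)$ and $j=|\partial_sc|$. For each $s$, $\partial_sc$ is a nontrivial Jacobi field which decays at $-\infty$, and hence is normal. Thus $c$ pulls the metric of $N$ back to

$$dt^2+j(s,t)^2ds^2. \tag{4.1}$$

*Step* 2. *If $\alpha>0$, then $\widetilde N$ is isometric to $\mathbb R^2$ with the metric* (4.1), *and $\partial_tj\ge0$.*

Suppose $j(s,t)\ne0$. Then the unit circle through $g^tv(s)$ is transverse to $W^u(q)$. By (∗), this circle contains vectors with $\Phi=\alpha$ which converge to $g^tv(s)$ from both sides. Since $\Phi$ is convex on the tangent plane, its one-sided derivatives along the circle exist, and so both vanish. Convexity and homogeneity now show that $g^tv(s)$ is critical.

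The condition $j\ne0$ is open. Lemma 3.2, applied at $g^tq$, therefore gives $\partial_t(j^2)\ge0$ wherever $j\neq0$, and hence everywhere. A nontrivial Jacobi field cannot vanish on a half-line, so $j>0$.

We claim that (4.1) is complete. Let $P$ be the period of $q$. The map $g^{2P}$ preserves each half of $W^{uu}(q)$. In either half, let $I$ be the parameter interval of an arc joining a point to its image. The arcs $g^{2kP}v(I)$, $k\ge0$, do not overlap, and the $k$th one contributes

$$\int_Ij(s,t+2kP)\,ds\ge\int_Ij(s,t)\,ds$$

to the length of $c(\cdot,t)$. So $\int j(s,t)\,ds$ diverges at both ends, for every $t$. A path of finite length stays in some half-plane $t\ge t_0$. There (4.1) dominates the complete metric $dt^2+j(s,t_0)^2ds^2$. This proves the claim.

Thus $c$ is a local isometry from a complete simply connected surface, that is, the universal covering. On $\widetilde N$ the function $b=t$ satisfies

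$$|\nabla b|=1,\qquad\nabla^2b=j\,\partial_tj\,ds^2\ge0.$$

Any two of its gradient lines remain a bounded distance apart as $t\to-\infty$.

*Step* 3. *If $\alpha>0$, then $N$ has no focal points.*

Call $v\in S\widetilde N$ *calibrated* if there is a convex $1$-Lipschitz function $\beta_v$ on $\widetilde N$ with $\beta_v(\gamma_v(t))=t$ for all $t\in\mathbb R$. The set $\mathcal C$ of calibrated vectors is closed, by the Arzelà–Ascoli theorem. It is invariant under deck transformations and contains all values of $\nabla b$.

Let $v\in\mathcal C$ be based at $z$. For small $\varepsilon>0$, the function $\varepsilon-d(\cdot,\gamma_v(\varepsilon))$ touches $\beta_v$ from below at $z$ and has gradient $v$ there. By convexity, $\beta_v(\gamma_{v'}(t))\ge t\langle v,v'\rangle$ for all $v'\in S_z\widetilde N$ and $t\in\mathbb R$. Since $\beta_v$ is $1$-Lipschitz,

$$d\big(\gamma_v(-t),\gamma_{v'}(-t)\big)\ge t\,(1-\langle v,v'\rangle)\qquad(t>0). \tag{4.2}$$

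Step 2 excludes $\chi(N)>0$. Suppose $\chi(N)=0$. Then the deck group has a subgroup $\mathbb Z^2$ of finite index, each of whose elements moves points a bounded distance. By (4.2) and the last sentence of Step 2, $\nabla b$ is invariant under $\mathbb Z^2$. Its divergence $\partial_tj/j\ge0$ has integral zero on the quotient torus. So $\partial_tj\equiv0$, which contradicts the decay of $j$ at $-\infty$.

Therefore $\chi(N)<0$. Fix an auxiliary hyperbolic metric on $N$. By Morse's lemma [M], minimizing rays in $\widetilde N$ stay within a uniform distance of hyperbolic rays. Hence

$$\mathcal C_z=\mathcal C\cap S_z\widetilde N\longrightarrow\partial_\infty\widetilde N,\qquad v\longmapsto\gamma_v(-\infty),$$

is well defined and continuous. It is injective by (4.2). Its image is compact and contains the orbit, under the deck group, of the common backward endpoint of the gradient lines of $b$. Every such orbit is dense in the circle $\partial_\infty\widetilde N$. So the map is a homeomorphism.

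No proper subset of a circle is homeomorphic to a circle. Thus $\mathcal C_z=S_z\widetilde N$ for every $z$. All geodesics of $\widetilde N$ are then minimizing, so $d(z,\cdot)$ is smooth away from $z$. Moreover

$$d(z,\cdot)=\sup_{v\in S_z\widetilde N}\beta_v$$

is convex. Lemma 4.1 applies with $Q=\nabla^2d(\gamma(-1),\cdot)$, and $N$ has no focal points.

*Step* 4. *Vanishing of $\Phi$.* Since $N$ has focal points, Step 3 shows that $\Phi=0$ on $\Lambda$. For the same reason, $\Phi=0$ on the reversed horseshoe $-\Lambda$.

Apply (∗) at a point where $j\ne0$. Over some open set $O\subset N$, both $\Sigma$ and a nearby $\Sigma_k^+$ are graphs of unit vector fields $X_1,X_2$. These are close and nowhere equal, hence linearly independent. The vectors $X_i$ are backward asymptotic to $\Lambda$, and the vectors $-X_i$ are forward asymptotic to $-\Lambda$. So $\Phi(\pm X_i)=0$. By Lemma 1.2, $\Phi$ vanishes on $T_zN$ for every $z\in O$.

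For any $p\in N$, the set $\exp_p^{-1}(O)$ is open and nonempty, so it spans $T_pN$. By invariance, $\Phi(\pm\xi)=0$ for every $\xi$ in this set. Hence $\Phi\equiv0$. □

*Proof of the Corollary.* Near a simple closed geodesic the hyperbolic metric is $h_0=dy^2+\cosh^2y\,dt^2$. Replace $\cosh y$ by

$$\cosh y-y^2\zeta(y/\delta),$$

where $\zeta$ is an even cutoff function equal to one near $0$. This changes the metric by $O(\delta)$ in $C^1$. The curve $y=0$ remains a geodesic, and the curvature along it is now $+1$. So there are conjugate points, and they persist when we approximate the new metric in $C^2$ by a real analytic metric $h$. By [D], Theorem B applies to $h$.

On the universal cover, $f=\cosh d_{h_0}(\cdot,o)$ satisfies $\nabla^2_{h_0}f=fh_0$ and $|df|_{h_0}\le f$. Hence $\nabla_h^2f\ge(1-C\delta)fh_0>0$ for small $\delta$. A harmonic map from $\mathbb S^l$, $l\ge2$, lifts to a map $\tilde u$ into the universal cover. Integrating $\Delta f(\tilde u)=\nabla^2_hf(\nabla\tilde u,\nabla\tilde u)$ shows that $\tilde u$ is constant. □

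## 5. Interior and boundary gradient estimates

Let $u$ be weakly harmonic, and let $B$ be a small ball or boundary half-ball. An $H^1$ map on such a domain has an $H^1$ lift $\tilde u:B\to\widetilde N$ [BC]. In particular $d(\tilde u,o)\in H^1(B)$.

**LEMMA 5.1.** *If $f$ is smooth and convex on $\widetilde N$ and $|\nabla f|\le C(1+d(\cdot,o))$, then*

$$\Delta f(\tilde u)\ge\nabla^2f(\nabla\tilde u,\nabla\tilde u)$$

*in the sense of distributions in the interior of $B$.*

*Proof.* Let $\psi\ge0$ be a test function. Let $\zeta$ decrease smoothly from $1$ on $[0,1]$ to $0$ on $[2,\infty)$. Test the equation with the projection to $N$ of

$$\psi\,\zeta(d(\tilde u,o)/R)\,\nabla f(\tilde u),$$

which is a bounded $H_0^1$ vector field tangent along $u$. The term containing $\zeta'$ is at most $C\int_{\{R\le d(\tilde u,o)\le2R\}}|\nabla u|^2$ in absolute value, so it tends to zero as $R\to\infty$. The term containing $\nabla\psi$ converges by dominated convergence, and the Hessian term by monotone convergence. □

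*Proof of Theorem* A. Let $N$ be any closed manifold without focal points. For each $z\in\widetilde N$, the function $d(\cdot,z)$ is convex, and $d(\cdot,z)^2$ is smooth with positive definite Hessian. Lemma 5.1 applies to $d(\cdot,z)^2$ and to $(\varepsilon+d(\cdot,z)^2)^{1/2}$. So both $d(\tilde u,z)^2$ and $d(\tilde u,z)$ are subharmonic.

In particular, $\tilde u$ is bounded near an interior point $x_0$, and there $\Delta d(\tilde u,o)^2\ge c|\nabla u|^2$ with $c>0$. The Riesz measure of a bounded subharmonic function has bounded Green potential. Hence $|x-x_0|^{2-n}|\nabla u|^2$ is integrable near $x_0$, and

$$r^{2-n}\int_{B_r(x_0)}|\nabla u|^2\to0\qquad\text{as }r\to0.$$

By the local maximum principle and Poincaré's inequality, there are points $z_r\in\widetilde N$ with

$$\sup_{B_{r/2}(x_0)}d(\tilde u,z_r)^2\le Cr^{-n}\int_{B_r(x_0)}d(\tilde u,z_r)^2\to0.$$

So $u$ is continuous in the interior.

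Now let $x_0\in\partial M$ and let $\phi$ be smooth. Extend $\phi$ smoothly to a half-ball $B$ at $x_0$. Choose a lift $\tilde\phi$ which agrees with the trace of $\tilde u$ on a subset of $B\cap\partial M$ of positive measure. The trace of $d(\tilde u,\tilde\phi)$ belongs to $H^{1/2}$, and on $B\cap\partial M$ it takes values in $\{0\}\cup[c,\infty)$ for some $c>0$. A characteristic function in $H^{1/2}$ of a ball is constant, so this trace vanishes.

Thus $d(\tilde u,\tilde\phi(x_0))$ is a nonnegative $H^1$ subsolution whose boundary values are continuous and vanish at $x_0$. It tends to zero at $x_0$, by the boundary estimates in [GT, §8.10]. So $u$ is continuous up to the boundary.

Continuous weakly harmonic maps are smooth, up to the boundary if the boundary values are smooth (see [SU], [LW2]). Since $\widetilde N$ supports a strictly convex function, $N$ carries no harmonic spheres. Lin's estimates for smooth maps, recalled in the Introduction, now give (0.1). This proves (ii) and (iii). The interior estimate and elliptic theory give local $C^2$ compactness for sequences of bounded energy, and hence (iv).

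Conversely, let $N$ belong to one of the two classes and have focal points. Theorem B with a constant $u_0$ shows that (ii) and (iii) fail. With a nonharmonic $u_0$ and $\varepsilon\to0$, it gives weakly harmonic maps of bounded energy which converge weakly to $u_0$. So (iv) fails as well. □

*Proof of Theorem* D. Suppose $u$ has a singular point. By Lemma 5.1, $h=f(\tilde u)$ is subharmonic near it; we take the upper semicontinuous representative. Since $f$ is proper, $\tilde u$ is locally bounded. So $\Delta h\ge c|\nabla u|^2$, with $c>0$, in an open ball $B$ in which the singular set $Z$ of $u$ is nonempty.

Given $\delta>0$, choose $x_0\in Z$ with $h(x_0)<\inf_Zh+\delta$. Then choose $R$ so that $h<\inf_Zh+\delta$ on $B_{8R}(x_0)\subset B$. For $y\in Z\cap B_{2R}(x_0)$ and $r\le2R$, the mean value formula gives

$$r^{2-n}\int_{B_r(y)}|\nabla u|^2\le C\Big(\sup_{B_{2r}(y)}h-h(y)\Big)\le C\delta, \tag{5.1}$$

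with $C$ independent of $\delta$.

The bound $C\delta$ extends to all $y\in B_R(x_0)$ and $r\le R$. If $r\ge\operatorname{dist}(y,Z)$, apply (5.1) with radius $2r$ at a nearest point of $Z$. For smaller $r$, use the monotonicity formula for smooth harmonic maps. By [RS], a weakly harmonic map is smooth in a ball if its normalized energy is sufficiently small on all subballs. For small $\delta$ this contradicts $x_0\in Z$. □

*Example* 5.2. The entropy hypothesis in Theorem B cannot be omitted. A torus with metric $dy^2+k(y)^2d\theta^2$ and nonconstant $k$ has focal points, yet all weakly harmonic maps into it are smooth. Indeed, a local lift satisfies $\operatorname{div}(k(y)^2\nabla\theta)=0$. The De Giorgi–Nash theorem gives $\int_{B_r}|\nabla\theta|^2\le Cr^{n-2+\beta}$ for some $\beta>0$. The equation $\Delta y=kk'|\nabla\theta|^2$ then shows that $y$, like $\theta$, is Hölder continuous.

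*Remark* 5.3. We do not know which other tori and Klein bottles of zero entropy share this property. Nor do we have a necessary and sufficient condition for general targets of dimension three or more.
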